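\documentclass{amsart}
\usepackage{amssymb,amsthm,amsmath,enumerate}

\def\C{\mathbb{C}}
\def\N{\mathbb{N}}
\def\P{\mathbb{P}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\T{\mathbb{T}}
\def\A{\mathbb{A}}
\def\kk{\mathbf{k}}
\def\cC{\mathcal{C}}
\def\cE{\mathcal{E}}
\def\cG{\mathcal{G}}
\def\cH{\mathcal{H}}
\def\cK{\mathcal{K}}
\def\cN{\mathcal{N}}
\def\cO{\mathcal{O}}
\def\fin{L^{\mathrm{fin}}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\gr}{gr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{maintheorem*}{Main Theorem}
\newtheorem*{fact*}{Fact}

\title{Complete algebraic vector fields in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

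\begin{document}

\begin{abstract}
We prove that every non-zero complete algebraic vector field on an affine variety preserves a rational fibration with positive-dimensional fibers on which its flow is linear. This extends to all dimensions the structure theorem behind the classifications on $\C^2$ and on Danielewski surfaces. We deduce birational normal forms for complete algebraic vector fields on affine threefolds, in particular on $\C^3$, and a description of all such fields on smooth affine varieties of non-negative logarithmic Kodaira dimension.
\end{abstract}

\maketitle

\section{Introduction}

An algebraic vector field is complete if its flow exists for all complex times. The flow is usually transcendental, and this makes such fields hard to describe. Anders\'en \cite{An} classified them on $(\C^*)^n$ by means of Nevanlinna theory. Brunella \cite{Br} classified them on $\C^2$, and Leuenberger \cite{Le} on the Danielewski surfaces $xy=p(z)$. The two-dimensional classifications start from the following result. It is due to Brunella for the plane, and in general to Kaliman, Kutzschebauch and Leuenberger, who build on work of Guillot and Rebelo \cite{GR}.

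\begin{fact*}[\cite{Br,KKL}]
Assume that the complete algebraic vector fields on a normal affine surface have no common non-constant rational first integral. Then the flow of each of them permutes the fibers of some regular function with general fiber $\C$ or $\C^*$.
\end{fact*}

The proofs use tools that are special to surfaces. In dimension three Rebelo and Reis \cite{RR} obtained restrictions which cover the homogeneous fields, and they describe the classification of complete polynomial vector fields on $\C^3$ as wide open. The purpose of this text is to construct an invariant fibration in every dimension.

In Section 2 we extract a valuation from the growth of the flow. In Section 3 we expand the regular functions into series along this valuation and conclude that certain Wronskians vanish. Section 4 turns this vanishing into a fibration, and Section 5 completes the proof of the theorem below. A variety $U$ is called \textit{$\A^1$-uniruled} if there is a dominant morphism $Z\times\C\to U$ with $\dim Z=\dim U-1$.

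\begin{maintheorem*}
Let $\nu\neq0$ be a complete algebraic vector field on an irreducible affine variety $X$.

(1) There are a dominant rational map $\pi:X\dashrightarrow Y$ with $\dim Y<\dim X$, a rational vector field $\mu$ on $Y$, a closed embedding $y:X\to\C^p$ and a matrix $A$ of rational functions on $Y$ such that
\[
\pi_*\nu=\mu\quad\text{and}\quad\nu(y)=(A\circ\pi)\cdot y .
\]
A connected linear algebraic group acts with a dense orbit on the closure of a general fiber of $\pi$.

(2) Let $X$ be smooth and not $\A^1$-uniruled, for instance of logarithmic Kodaira dimension $\bar\kappa(X)\geq0$. Then there are an \'etale morphism $U_r\to X$, a tower of principal $\C^*$-bundles $U_r\to\cdots\to U_1\to U_0$ and regular vector fields $\nu_j$ on $U_j$ such that $\nu_r$ is the lift of $\nu$, $\nu_0=0$, and for $j\geq1$ the field $\nu_j$ is $\C^*$-invariant and projects to $\nu_{j-1}$. In local trivializations, with $u\in U_0$,
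\[
\nu=\sum_{j=1}^r a_j(u,z_1,\ldots,z_{j-1})\,z_j\frac{\partial}{\partial z_j}.
\]
Conversely, every algebraic vector field on $X$ admitting such a tower is complete.

(3) Let $\dim X\leq3$, and assume that $\nu$ has no non-constant rational first integral. Then one of the following holds, where $\dot x=1$ or $\dot x=\alpha x$ with $\alpha\in\C^*$:
\begin{enumerate}[(a)]
\item $\nu(y)=Ay$ for a closed embedding $y$ and a constant matrix $A$;
\item $\nu(y)=A(x)y$ for a closed embedding $y$, a function $x\in\C(X)$ and a matrix $A$ over $\C(x)$;
\item $\dim X=3$, and a finite extension of $\C(X)$ is of the form $\C(x,w,z)$ with
\[
\dot w=a_0(x)+a_1(x)w+a_2(x)w^2,\qquad \dot z=b_0(x,w)+b_1(x,w)z
\]
for rational functions $a_i$ and $b_i$.
\end{enumerate}
\end{maintheorem*}

By (1), every map of the flow is linear on a general fiber of $\pi$. For surfaces this is a birational form of the Fact. Part (2) extends Anders\'en's description from tori to, among others, all smooth affine log Calabi--Yau varieties. It implies that the algebraic density property forces $\bar\kappa=-\infty$ (Corollary \ref{density}). The assumption on first integrals in (3) holds on the Zariski closure of any orbit. Hence every orbit of a complete polynomial vector field on $\C^3$ is obtained by successively solving algebraic equations and linear differential equations.

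Parts (1) and (3) are birational statements. We do not determine which coefficients give a regular field on a prescribed variety. Moreover, for $\A^1$-uniruled $X$ of dimension at least four we do not know whether the field $\mu$ is again built from linear equations.

\section{A valuation attached to the flow}

\subsection{Wronskians}
Throughout, $X$ and $\nu$ are as in the Main Theorem, $n=\dim X$, and $\Phi_t$ is the flow. Fix non-zero generators $y_1,\ldots,y_p$ of $\C[X]$ and put
\[
W=\mathrm{span}_\C\{1,\ \nu^j(y_i)\ :\ j\geq0,\ 1\leq i\leq p\}.
\]
Our goal is to show that $W$ has finite rank over a subfield of $\C(X)$ of transcendence degree less than $n$.

Let $\kk_0\subset\C$ be a countable field over which $X\subset\C^p$ and $\nu$ are defined, and let $F_0=\kk_0(y_1,\ldots,y_p)$. Identify the polydisc $\{|x_i|<3\}\subset\C^n$ with an open subset of $X_{\mathrm{reg}}$, and identify $f\in\C(X)$ with the function $f(\Phi_t(x))$ of $(x,t)$. We write $\partial_0=\partial/\partial t$ and $\partial_i=\partial/\partial x_i$, so that $\partial_0$ extends $\nu$. Let $\cH$ be the $\kk_0$-algebra generated by the $y_i$ and all their partial derivatives. It is a countable ring of holomorphic functions. Denote its fraction field by $\cK\supset F_0$.

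A \textit{word of length $\leq m$} is a product of at most $m$ of the functions $\nu^j(y_i)$. For $m,k\geq1$ and $N=\binom{n+k}{n}$, a \textit{Wronskian of type $(m,k)$} is a determinant
\[
w=\det\big(\partial^bf_j\big)_{|b|\leq k,\ 1\leq j\leq N}\in\cH,\qquad\partial^b=\partial_1^{b_1}\cdots\partial_n^{b_n},
\]
where $f_1,\ldots,f_N$ are words of length $\leq m$. Sections 2 and 3 prove the following statement.

\begin{theorem}\label{vanishing}
If $\nu$ is not locally nilpotent, then there is a constant $C_0>0$ such that all Wronskians of type $(m,k)$ with $k>C_0m$ vanish.
\end{theorem}

\subsection{The valuation}
We pass to normalized subharmonic limits, as in the potential-theoretic approach to value distribution of Eremenko and Sodin \cite{ES}.

\begin{proposition}\label{valuation}
Assume that $\nu$ is not locally nilpotent. For $l\geq1$ let $w_l$ be a non-zero Wronskian of type $(m_l,k_l)$ and size $N_l$, with $k_l\geq4^lm_l$. Then there are a valuation $v:\cK^*\to\R$, trivial on $\kk_0$, and an additive map $\lambda:v(\cK^*)\to\C$ such that:
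\begin{enumerate}[(a)]
\item $v(\partial_if)\geq v(f)$ for all $f\in\cK^*$ and $0\leq i\leq n$;
\item if $v(\partial_0f)>v(f)$, then $\lambda(v(f))=0$;
\item $\lambda(v(y_i))\neq0$ for some $i$;
\item $v(w_l)/(N_lk_l)\to0$.
\end{enumerate}
\end{proposition}

\begin{proof}
\textit{Step 1: choice of scales.} Put $\psi=\log\max(1,|y_1|,\ldots,|y_p|)$. For $0\leq s\leq1$ let $T(s,\sigma)$ be the mean of $\psi$ over the torus $|x_i|=e^s$, $|t|=e^\sigma$. This function is continuous, convex and non-decreasing in both variables. If $T(0,\sigma)=O(\sigma)$, then by Poisson's inequality the $y_i$ are polynomials in $t$, and $\nu$ is locally nilpotent. Hence $T(0,\sigma)/\sigma\to\infty$.

Let $q$ be a large integer. All asymptotic notation refers to $q\to\infty$. Put $\chi(s)=T(s,(1+s)q)/q$, so that $\chi(0)\to\infty$. There is $s\in[0,2/\chi(0)]$ with $\chi(s+1/\chi(s))\leq2\chi(s)$. Indeed, otherwise the iterates of $s\mapsto s+1/\chi(s)$ starting at $0$ would stay in this interval while $\chi$ doubles at each step. Fix such an $s$ and put
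\[
\theta=\chi(s),\qquad\sigma^*=(1+s+1/\theta)q,\qquad g(\eta)=T(s,\sigma^*-\eta q).
\]
Then $g(0)\leq2\theta q$, $g(1/\theta)=\theta q$, and $g(\eta)\leq T(1,0)$ for $\eta\geq2$.

Run through the numbers $\eta=2^i/\theta$, $i\geq0$, and stop at the first one with $g(2\eta)\leq0.9\,g(\eta)$. Every $\eta<4$ that is reached satisfies $g(\eta)\geq0.9^i\theta q\geq q\sqrt\theta/2>T(1,0)$. So we stop at some $\eta<2$. With $M=g(\eta)$ we have
\begin{equation}\label{scales}
g(\eta/2)\leq2M,\qquad g(2\eta)\leq0.9\,M,\qquad q+\log\theta=o(M).
\end{equation}
Let $\Omega=\{z\in\C:|z+3|<5/2\}$ and substitute
\[
x_i=\zeta_ie^s,\qquad t=\zeta_0e^{\sigma^*+\eta qz},\qquad \zeta\in(S^1)^{n+1},\ z\in\Omega.
\]
Let $\E$ denote the mean over $\zeta$. Then $\E\psi=g(-\eta\,\mathrm{Re}\,z)\leq2M$. Moreover $\log|t|=O(q)$ and $\log|t|\leq\sigma^*-1/\theta$.

\textit{Step 2: estimates in the mean.} For a fixed $h\in\cH\setminus\{0\}$ we claim that, uniformly in $z$,
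\begin{equation}\label{means}
\E\log|h|\geq-O(q),\qquad\E\log^+|\partial_ih/h|=o(M).
\end{equation}
The mean of $\log|h|$ over a torus is a finite convex function of the logarithms of the radii. So it has an affine minorant, which gives the first estimate.

For the second one, Poisson's inequality and $T(s+1/\theta,\sigma^*)\leq2\theta q$ give $\psi=O(\theta^{n+2}q)$ for $\log|x_i|\leq s+1/(2\theta)$ and $\log|t|\leq\sigma^*-1/(2\theta)$. By Cauchy's estimates, $\log|h|\leq O(\theta^{n+2}q)$ on our tori, even after their radii are enlarged by a factor $e^\delta$ with $\delta=1/(4\theta)$. Now use the lemma on the logarithmic derivative \cite[Lemma 2.3]{Hay}. If $\varphi$ is holomorphic on $|\xi|\leq re^\delta$ and $\varphi(0)\neq0$, it bounds the mean of $\log^+|\xi\varphi'/\varphi|$ over $|\xi|=r$ by an absolute constant times
\[
1+\log\frac1\delta+\log\Big(1+\log\frac{\max|\varphi|}{|\varphi(0)|}\Big).
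\]
Let $\xi$ be one of $t,x_1,\ldots,x_n$, and take $\varphi=h/\xi^a$, where $\xi^a$ is the largest power dividing $h$. Average over the other variables, using the concavity of the logarithm and the first estimate for $\varphi|_{\xi=0}$. The result is $O(q+\log\theta)$, which proves (\ref{means}).

A word of length $\leq m$ is bounded by $e^{m\psi}$. Its non-zero derivatives are obtained from it by multiplication with factors $\partial_ih/h$. Thus (\ref{means}) gives, for fixed $h$ and $l$,
\begin{equation}\label{heights}
\E\big|\log|h|\big|=O(M),\qquad\E\big|\log|w_l|\big|\leq(4N_lm_l+o(1))M.
\end{equation}

\textit{Step 3: choice of $\zeta$.} Let $\Delta(\zeta)$ be the mean of $\psi$ over the disc $|z+1|<1/4$ minus its mean over the disc $|z+3|<1/4$. By (\ref{scales}) and convexity, $\E\Delta\geq M/10$. Enumerate as $Z_1,Z_2,\ldots$ the following non-negative functions of $\zeta$, where $h\in\cH\setminus\{0\}$, $0\leq i\leq n$ and $a,l\geq1$ are integers:
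\[
\varepsilon_h\int_\Omega\big|\log|h|\big|,\qquad a\int_\Omega\log^+\Big|\frac{\partial_ih}{h}\Big|,\qquad\frac{\varepsilon\,2^l}{N_lk_l}\int_\Omega\big|\log|w_l|\big| .
\]
By (\ref{means}) and (\ref{heights}) we can choose $\varepsilon_h,\varepsilon>0$ such that $\sum_j\limsup_q\E Z_j/M<1/20$. If $J(q)\to\infty$ slowly enough, then $\Delta-\sum_{j\leq J(q)}Z_j$ has mean at least $M/20$. So for every large $q$ we can fix $\zeta$ with
\begin{equation}\label{selection}
\Delta\geq M/20\qquad\text{and}\qquad Z_j\leq\Delta\quad\text{for }j\leq J(q).
\end{equation}

\textit{Step 4: the limit.} For each $h\neq0$ the subharmonic functions $\Delta^{-1}\log|h|$ of $z$ are eventually bounded in $L^1(\Omega)$. Along a diagonal subsequence they converge to a subharmonic function $u_h$ in $W^{1,1}_{\mathrm{loc}}$ \cite[Theorems 3.2.12 and 3.2.13]{Ho}. We may assume that the functions and their gradients also converge almost everywhere. Put $u_{h_1/h_2}=u_{h_1}-u_{h_2}$. Since $\cK$ is countable, the following holds at almost every point of $\Omega$:
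\begin{itemize}
\item $f\mapsto-u_f$ is a valuation of $\cK$ which is trivial on $\kk_0$;
\item $u_{\partial_ih}\leq u_h$ for $h\in\cH$ with $\partial_ih\neq0$, by (\ref{selection});
\item $u_{w_l}/(N_lk_l)\to0$, because the $L^1$-norms are at most $2^{-l}/\varepsilon$;
\item $u_f=0$ implies $\nabla u_f=0$, because the gradient of a Sobolev function vanishes almost everywhere on a level set.
\end{itemize}
The means of $\max(0,u_{y_1},\ldots,u_{y_p})$ over the two discs of Step 3 differ by $1$. So some $\nabla u_{y_i}$ is non-zero on a set of positive measure. Take a point $z_0$ of this set at which all of the above holds, and put
\[
v(f)=-u_f(z_0),\qquad\lambda(v(f))=2\frac{\partial u_f}{\partial z}(z_0)=\lim\frac{\eta qt}{\Delta}\cdot\frac{\partial_0f}{f}\bigg|_{z=z_0}.
\]
The last item shows that $\lambda$ is well defined. Claims (c) and (d) are clear, and (a) passes from $\cH$ to $\cK$ by logarithmic differentiation. If $v(\partial_0f)>v(f)$, then $|\partial_0f/f|\leq e^{-c\Delta}$ at $z_0$ for some $c>0$ and large $q$. Since $\eta q|t|\leq e^{O(q)}=e^{o(\Delta)}$, this gives (b).
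\end{proof}

\section{Series expansions along the valuation}

In this section $v$ and $\lambda$ satisfy (a), (b) and (c) of Proposition \ref{valuation}. We write $f'=\partial f=\partial_0f$ and extend $\lambda$ linearly to $\Gamma=\Q\cdot v(\cK^*)$, which is a dense subgroup of $\R$.

\subsection{Embedding into a field of series}
A valued differential field is \textit{monotone} if $v(f')\geq v(f)$ for all $f$. Its residue field then inherits a derivation. A differential field $\kk$ is \textit{linearly surjective} if every non-zero operator in $\kk[\partial]$ maps $\kk$ onto $\kk$. We collect what we need from the book of Aschenbrenner, van den Dries and van der Hoeven, which extends work of Scanlon \cite{Sc}.

\begin{proposition}[\cite{ADH}]\label{adh}
Consider monotone fields of residue characteristic zero with value group in $\R$.
\begin{enumerate}[(a)]
\item Algebraic extensions are monotone. Every differential extension of the residue field is realized by a monotone extension with the same value group (Section 6.3).
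\item If the residue field is linearly surjective, then there is a spherically complete immediate monotone extension $L$, and it is unique up to isomorphism (Corollary 6.9.5 and Theorem 7.4.3).
\item This field $L$ is differential-henselian (Theorem 7.0.1). In particular, $z'=\varepsilon(1+z)$ has a solution with $v(z)>0$ whenever $v(\varepsilon)>0$. Moreover, every differential subfield of the valuation ring lies in one that maps onto the residue field (Proposition 7.1.3 and its proof).
\end{enumerate}
\end{proposition}

For a differential field $\kk$ and an additive map $c:\Gamma\to\kk$, let $\kk((\tau^\Gamma))_c$ be the field of series $\sum a_\gamma\tau^\gamma$ with well-ordered support, with the derivation
\[
\Big(\sum a_\gamma\tau^\gamma\Big)'=\sum\big(a_\gamma'+c(\gamma)a_\gamma\big)\tau^\gamma .
\]
Note that differentiation does not enlarge supports. These fields, and the way they are used in the next proof, come from Hakobyan \cite{Ha}. We call $\lambda(\gamma)$ the \textit{frequency} of a term $a\tau^\gamma$.

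\begin{lemma}\label{embedding}
The valued differential field $\cK$ embeds over $\kk_0$ into a field $L=\kk((\tau^\Gamma))_c$ with $\kk\supset\kk_0$, in which all terms of a constant have frequency $0$.
\end{lemma}

\begin{proof}
For a differential field $\kk$ put $\kk^\dagger=\{a'/a:a\in\kk^*\}$. Call an extension $\kk_1\subset\kk_2$ \textit{harmless} if every element of $\kk_1\cap\kk_2^\dagger$ has a positive integer multiple in $\kk_1^\dagger$. Taking norms shows that algebraic extensions are harmless.

Let $\kk_1$ be algebraically closed, let $A\in\kk_1[\partial]$ be irreducible of order $r\geq1$, and let $b\in\kk_1\setminus A(\kk_1)$. We claim that adjoining a generic solution $u$ of $Au=b$ is harmless. The differential Galois group acts on the affine space of solutions with irreducible linear part and without a fixed point. If it contained no non-zero translation, then it would be reductive and would have a fixed point. By irreducibility it therefore contains all translations. A non-constant polynomial $P\in\kk_1[u,\ldots,u^{(r-1)}]$ dividing $P'$ would define an invariant hypersurface in the space of solutions, so there is none. If $a'/a\in\kk_1$, then the numerator and the denominator of $a$ divide their derivatives. Hence $a\in\kk_1$, which proves the claim.

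Every operator is a product of irreducible ones. So by iterating these two steps we get a harmless extension $\kk$ of the residue field $\kk_\cK$ of $\cK$ which is algebraically closed and linearly surjective. By Proposition \ref{adh}(a),(b) there is a spherically complete monotone extension $L\supset\cK$ with value group $\Gamma$ and residue field $\kk$. It is algebraically closed. By \ref{adh}(c) we may regard $\kk$ as a differential subfield of $L$ containing $\kk_0$.

Given $f\in L^*$, write $f'/f=a+\varepsilon$ with $a\in\kk$ and $v(\varepsilon)>0$. With $z$ as in \ref{adh}(c), the element $f/(1+z)$ has logarithmic derivative $a$. Apply this to elements whose values form a $\Q$-basis of $\Gamma$, and choose compatible roots. We get a multiplicative section $\gamma\mapsto\tau^\gamma$ of $v$ with $c(\gamma):=(\tau^\gamma)'/\tau^\gamma\in\kk$. Both $L$ and $\kk((\tau^\Gamma))_c$ are spherically complete immediate monotone extensions of $\kk(\tau^\Gamma)$. They are isomorphic by \ref{adh}(b).

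Finally, every term $a\tau^\gamma\neq0$ of a constant is itself constant, so $c(\gamma)\in\kk^\dagger$. Take $f\in\cK$ such that $v(f)$ is a positive integer multiple of $\gamma$. The residue of $f'/f$ lies in $\kk_\cK\cap\kk^\dagger$. After replacing $f$ by a power, it lies in $\kk_\cK^\dagger$. After dividing $f$ by an element of value $0$, it vanishes. Now Proposition \ref{valuation}(b) gives $\lambda(\gamma)=0$.
\end{proof}

\subsection{Frequencies of differentially algebraic series}
The next proposition is an analogue of the theorems of Ostrowski and of Grigoriev and Singer \cite{GS} on the exponents of series solutions. Its proof adapts their Newton polygon argument.

\begin{proposition}\label{frequencies}
Let $y\in L^*$ satisfy an algebraic differential equation over $\kk_0$. Then there are a finite set $\Sigma\subset\C$ and $C>0$ such that for every $\gamma\in\supp y$ the frequency $\lambda(\gamma)$ is a sum of at most $C(1+\gamma-v(y))$ elements of $\Sigma$.
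\end{proposition}

Let $\fin\subset L$ be the differential subring of series with only finitely many frequencies. The valuation of a differential polynomial is the least valuation of its coefficients.

\begin{lemma}\label{quasilinear}
Let $0\neq A\in\kk[\partial]$, and let $R$ be a differential polynomial over $\fin$ with $v(R)>0$. Assume that $z\in L^*$ satisfies $v(z)>0$ and $v(A(z)+R(z))\geq\beta$, where $0<\beta\leq\infty$. Then there are a finite set $\Sigma$ and $\varepsilon>0$ such that $\lambda(\gamma)$ is a sum of at most $\gamma/\varepsilon$ elements of $\Sigma$ for all $\gamma\in\supp z$ with $\gamma<\beta$.
\end{lemma}

\begin{proof}
Call a frequency resonant if $A$ kills a non-zero term of this frequency. By Lemma \ref{embedding}, terms of distinct frequencies are linearly independent over the constants of $L$. So there are only finitely many resonant frequencies. Let $\Sigma$ consist of these and of the frequencies of the coefficients of $R$, and put $\varepsilon=\min(v(z),v(R))$.

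We use induction over the well-ordered set $\supp z$. If $\lambda(\gamma)$ is resonant, the claim holds because $\gamma\geq\varepsilon$. Otherwise $\gamma\in\supp A(z)$, and therefore $\gamma\in\supp R(z)$. Thus $\gamma=\delta+\gamma_1+\cdots+\gamma_d$, where $d\geq0$, $\gamma_i\in\supp z$, and $\delta\geq\varepsilon$ lies in the support of a coefficient of $R$. All $\gamma_i$ are smaller than $\gamma$, and the claim follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{frequencies}]
We may assume that $y\notin\fin$. For a differential polynomial $Q$ over $\kk_0$ write $Q(y+Z)=\sum_eQ_e(Z)$, with $Q_e$ homogeneous of degree $e$. Let $y_{\leq\alpha}$ and $y_{<\alpha}$ denote the truncations of $y$. Assume that we are given $Q$ with $Q_1\neq0$, an element $\alpha\in\Gamma$ and $\beta\in(\alpha,\infty]$ such that
\begin{equation}\label{newton}
y_{\leq\alpha}\in\fin,\qquad v(Q_0)\geq v(Q_1)+\beta,\qquad v(Q_e)+e\alpha>v(Q_1)+\alpha\quad(e\geq2).
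\end{equation}
Write $y=y_{\leq\alpha}+\tau^\alpha z$, so that $v(z)>0$. The differential polynomial
\[
\tau^{-v(Q_1)-\alpha}\,Q(y_{\leq\alpha}+\tau^\alpha Z)=\tau^{-v(Q_1)-\alpha}\sum_eQ_e\big(\tau^\alpha(Z-z)\big)
\]
has coefficients in $\fin$, as the left side shows. The right side shows that it equals $A+R$ with $0\neq A\in\kk[\partial]$ and $v(R)>0$. Its value at $z$ has valuation at least $\beta-\alpha$. So Lemma \ref{quasilinear} proves the proposition for the exponents $\gamma<\beta$.

Let $P\neq0$ be a differential polynomial over $\kk_0$ of least degree with $P(y)=0$. Then $P_0=0$ and $P_1\neq0$. Put $\beta=\sup\{\alpha:y_{\leq\alpha}\in\fin\}$. If $\beta=\infty$, then (\ref{newton}) holds for $Q=P$ and large $\alpha$, and we are done.

Assume that $\beta<\infty$. Let $d\geq1$ be the largest index at which $v(P_d)+d\beta$ is minimal. The coefficients of $P_d$ are non-zero rational multiples of the partial derivatives of $P$ of order $d$, evaluated at $y$. So some partial derivative $Q$ of $P$ of order $d-1$ has $v(Q_1)=v(P_d)$. Since $v(Q_e)\geq v(P_{e+d-1})$, the choice of $d$ gives
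\[
v(Q_0)\geq v(Q_1)+\beta,\qquad v(Q_e)+e\beta>v(Q_1)+\beta\quad(e\geq2).
\]
Hence (\ref{newton}) holds for $\alpha<\beta$ close to $\beta$, and we get $y_{<\beta}\in\fin$. The support of $y$ is well ordered, so it misses an interval $(\beta,\beta']$ with $\beta'>\beta$. Then $y_{\leq\beta'}\in\fin$, contrary to the definition of $\beta$.
\end{proof}

\subsection{The valuation of a Wronskian}

\begin{proposition}\label{gain}
There are $c_1,C_1>0$ such that every Wronskian $w$ of type $(m,k)$ and size $N$ satisfies $v(w)\geq N\big(c_1k/(n+1)-C_1m\big)$.
\end{proposition}

\begin{proof}
The field $F_0$ is $\nu$-stable and has finite transcendence degree over $\kk_0$. So Proposition \ref{frequencies} applies to $y_1,\ldots,y_p$, with a common set $\Sigma$. Choose an additive map $\ell:\C\to\Q$ which is integral on $\Sigma$ and non-zero at some $\lambda(v(y_i))$. Define a $\kk$-linear derivation of $L$ by
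\[
E\Big(\sum a_\gamma\tau^\gamma\Big)=\sum\ell(\lambda(\gamma))\,a_\gamma\tau^\gamma .
\]
Let $f$ be a word of length $\leq m$. Every $\gamma\in\supp f$ is a sum of at most $m$ elements of $\bigcup_i\supp y_i$. Hence $\ell(\lambda(\gamma))$ is an integer, and $\gamma\geq2c_1|\ell(\lambda(\gamma))|-C_1m$ with positive constants independent of $f$ and $m$. For $a\geq0$ let $p_a$ be a monic integer polynomial of degree $a$ vanishing at all integers $j$ with $|j|<a/2$. Then
\begin{equation}\label{small}
v(p_a(E)f)\geq c_1a-C_1m.
\end{equation}

The derivations $\partial_1,\ldots,\partial_n$ form an $L$-basis of $\Der_{\kk_0}(F_0,L)$, so $E=\sum e_j\partial_j$ on $F_0$. We have $v(Ey_i)=v(y_i)$ for some $i$. By Proposition \ref{valuation}(a), some $e_j$ has $v(e_j)\leq0$, say $e_1$. The operators $\partial^b$ with $|b|\leq a$ form an $L$-basis of the $\kk_0$-linear differential operators $F_0\to L$ of order $\leq a$. Comparing symbols, we see that $e_1^{-a}p_a(E)$ agrees on $F_0$ with an operator
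\[
D_a=\partial_1^a+\sum_{|b|\leq a,\ b_1<a}e_{a,b}\,\partial^b,\qquad e_{a,b}\in L.
\]
Let $f_1,\ldots,f_N$ be the words defining $w$. By (\ref{small}) we have $v(D_af_j)\geq c_1a-C_1m$ for all $j$.

We can replace the $e_{a,b}$ by elements of $\cK$ and keep these $N$ inequalities. Indeed, the distance in the maximum norm from a vector of $\cK^N$ to a subspace does not change under extension of the valued field. To see this, choose a basis of the subspace whose matrix has entries in the valuation ring and contains an identity block. Over any extension the distance is attained by clearing the coordinates of this block.

Now replace the row $\partial^b$ of the Wronskian matrix by the row $\partial_2^{b_2}\cdots\partial_n^{b_n}D_{b_1}$. This adds a combination of rows with smaller $b_1$, so the determinant is unchanged. By Proposition \ref{valuation}(a), the entries of the new row have valuation at least $c_1b_1-C_1m$. The claim follows from $\sum_{|b|\leq k}b_1=Nk/(n+1)$.
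\end{proof}

\begin{proof}[Proof of Theorem \ref{vanishing}]
If the theorem fails, then there are Wronskians $w_l$ as in Proposition \ref{valuation}. For the resulting valuation, Proposition \ref{gain} gives $\liminf v(w_l)/(N_lk_l)>0$. This contradicts Proposition \ref{valuation}(d).
\end{proof}

\section{The invariant fibration}

Let $F=\C(X)$, and let $\cC\subset F$ be the field of rational first integrals of $\nu$. It is algebraically closed in $F$. We say that $W$ has \textit{finite rank} over a subfield $K'$ of an extension of $F$ if $\dim_{K'}K'W<\infty$. We use three known results, in which $\epsilon$ denotes the Seshadri constant.

\begin{proposition}\label{known}
Let $\mathcal L$ be an ample line bundle on an irreducible projective variety.
\begin{enumerate}[(a)]
\item (Demailly, see \cite[Theorem 5.1.17]{La}) Let $x$ be a smooth point, and let $s_m$ be the largest $k$ such that the sections of $\mathcal L^m$ generate $k$-jets at $x$. Then $\epsilon(\mathcal L,x)=\lim s_m/m$.
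\item \cite[Theorem 3.1]{EKL} Let $B$ be a proper closed subset and $\alpha>0$. If $\mathcal L^d\cdot Z\geq(d\alpha)^d$ for every irreducible subvariety $Z\not\subset B$ of dimension $d\geq1$, then $\epsilon(\mathcal L,x)\geq\alpha$ at a very general point $x$.
\item \cite{Ga} Let $D$ be a filtered $\Q$-algebra such that $\gr D$ is commutative and noetherian. For every left ideal $I$, the ideal $\sqrt{\gr I}$ is closed under the Poisson bracket.
\end{enumerate}
\end{proposition}

\begin{lemma}\label{curves}
There are an algebraic extension $F'$ of $F$ and a field $\cC\subset K'\subset F'$ such that $F'$ has transcendence degree $1$ over $K'$ and $W$ has finite rank over $K'$.
\end{lemma}

\begin{proof}
It is enough to prove this for all pairs $(X,\nu)$ with the weaker condition $\C\subset K'$. Indeed, $X'=\Spec(\bar\cC\otimes_\cC\cC[y_1,\ldots,y_p])$ is an irreducible variety over $\bar\cC$. Since $\kk_0$ is countable, there is an isomorphism $\bar\cC\cong\C$ over $\kk_0$. It turns $X'$ into a closed subvariety of $X$ to which $\nu$ is tangent. The restriction of $\nu$ is complete and non-zero, and the weaker statement for $X'$ gives the lemma for $X$.

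If $\nu$ is locally nilpotent, then $\dim_\C W<\infty$ and there is nothing to prove. Otherwise let $W_r$ be the span of $1$ and the $\nu^j(y_i)$ with $j\leq r$. It embeds $X$ into a projective space. Let $X_r$ be the closure and $\mathcal L_r=\cO_{X_r}(1)$. For large $m$ the sections of $\mathcal L_r^m$ are linear combinations of words of length $\leq m$. If they generate $k$-jets at one point of $X_{\mathrm{reg}}$, then they do so at a general point, and some Wronskian of type $(m,k)$ is non-zero. Theorem \ref{vanishing} and Proposition \ref{known}(a) therefore give
\[
\epsilon(\mathcal L_r,x)\leq C_0\qquad\text{for all }r\text{ and all }x\in X_{\mathrm{reg}}.
\]
Put $d=(n(C_0+1))^n$. By Proposition \ref{known}(b), the irreducible positive-dimensional subvarieties $Z\subset X$ of $\mathcal L_r$-degree at most $d$ have dense union. Such a $Z$ has $\mathcal L_0$-degree at most $d$, since linear projection does not increase the degree. It also satisfies $\dim W_r|_Z\leq d+n$, by the lower bound for the degree of a non-degenerate variety.

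The irreducible positive-dimensional subvarieties of $\mathcal L_0$-degree at most $d$ are the members of finitely many flat families with integral fibers. On their parameter spaces the conditions $\dim W_r|_Z\leq d+n$ define a decreasing sequence of closed subsets, and this sequence stabilizes. Hence there is an algebraic family of subvarieties with dense union and $\dim W|_Z\leq d+n$. Cutting its members and its parameter space by general hyperplanes, we get an $(n-1)$-dimensional family of irreducible curves with the same two properties. Let $F'$ and $K'$ be the function fields of its total space and of its base.
\end{proof}

The flow need not preserve this family of curves. The next proposition replaces it by a canonical fibration.

\begin{proposition}\label{field}
There is a $\nu$-stable field $\cC\subset K\subsetneq F$, algebraically closed in $F$, over which $W$ has finite rank. It is minimal in the following sense: if $F'/F$ is algebraic and $W$ has finite rank over a field $\cC\subset K'\subset F'$, then $K$ is algebraic over $K'$.
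\end{proposition}

\begin{proof}
Let $\cG\subset\Der(F/\cC)$ be an $F$-subspace with $[\cG,\cG]\subset\cG$ and $[\nu,\cG]\subset\cG$. Let $D$ be the ring of differential operators generated by $F$ and $\cG$, so that $\gr D=\mathrm{Sym}_F\,\cG$. Let $I\subset D$ be the left ideal annihilating $W$, and put
\[
\cG^\flat=\cG\cap\sqrt{\gr I}.
\]
By Proposition \ref{known}(c) this space is closed under brackets. The derivation $[\nu,\cdot]$ preserves $D$ and its filtration, and it preserves $I$ because $\nu(W)\subset W$. In characteristic zero it then preserves $\sqrt{\gr I}$. Thus $[\nu,\cG^\flat]\subset\cG^\flat$.

Start with $\Der(F/\cC)$ and repeat this operation until $\cG^\flat=\cG$. Let $K$ be the field of elements killed by the final $\cG$. It contains $\cC$, is $\nu$-stable and is algebraically closed in $F$. Since $\cG\subset\sqrt{\gr I}$, the module $D/I$ has finite dimension over $F$. So its solutions in $F$, among which is $W$, form a finite-dimensional space over $K$.

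Let $F'$ and $K'$ be as in the statement, and let $0\neq\xi\in\Der(F'/K')$. Since $W$ has finite rank over the constants of $\xi$, it is annihilated by a monic operator in $F'[\xi]$. The formation of $D$, $I$ and $\cG^\flat$ commutes with the extension $F'/F$. Hence $\xi\in F'\otimes\cG$ implies $\xi\in F'\otimes\cG^\flat$ at every step, and so $\xi$ kills $K$. This proves that $K$ is algebraic over $K'$. Lemma \ref{curves} now shows that $K\neq F$.
\end{proof}

\section{Proof of the Main Theorem}

\subsection{The general case}
Let $K$ be the field of Proposition \ref{field}, and let $Y$ be a smooth projective model of $K$. We get a map $\pi:X\dashrightarrow Y$ with $\dim Y<n$ and a vector field $\mu=\nu|_K$. Enlarge the list $y_1,\ldots,y_p$ by finitely many elements of $W$ so that it spans $KW$ over $K$. Then $\nu(y)=Ay$ for a matrix $A$ over $K$.

The closure of the geometric generic fiber of $\pi$ is the spectrum of the domain
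\[
S=\bar K\otimes_KK[y_1,\ldots,y_p].
\]
It is generated by a finite-dimensional differential module over $\bar K$, and its fraction field has the same constants $\bar\cC$ as $\bar K$. So $S$ is a solution algebra in the sense of Andr\'e. By \cite[Sections 1.4, 2.5 and 3]{Andre} there are a linear algebraic group $G$ over $\bar\cC$ (the differential Galois group), an affine $G$-variety $Z$ with a dense orbit and an isomorphism
\begin{equation}\label{galois}
S\cong\bar K\otimes_{\bar\cC}\bar\cC[Z],
\end{equation}
under which the $\nu$-stable $\bar K$-subspaces are those spanned by $G$-submodules. The group $G$ is connected because $\bar K$ is algebraically closed. Spreading out over a finite cover of an open subset of $Y$ proves part (1).

\subsection{Toric fibers}
We need two lemmas. The first is a simple case of a result of Forstneri\v c \cite{Fo}.

\begin{lemma}\label{dense}
An algebraic vector field $\xi$ on an affine variety is complete if its integral curves through the points of a dense Zariski open subset $U$ are entire.
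\end{lemma}

\begin{proof}
For a regular function $f$ and $R>0$, the sequence $\xi^j(f)R^j/j!$ is locally uniformly bounded on $U$. Every point is the center of a holomorphic disc with boundary in $U$. By the maximum principle the Taylor series of the flow converges at this point for all times.
\end{proof}

\begin{lemma}\label{torus}
Assume that $G$ acts on $Z$ through a torus, and let $d=n-\dim Y$. Then there are a normal affine variety $X'$, a generically finite dominant morphism $X'\to X$ and an effective action of $\T=(\C^*)^d$ on $X'$ with the following properties. The field $\nu$ lifts to a complete $\T$-invariant vector field on $X'$, which descends to a complete vector field on $Y'=X'/\!/\T$. The geometric generic fiber of $X'\to Y'$ has a dense free orbit, and this orbit meets no proper closed $\nu$-invariant subset of $X'$.
\end{lemma}

\begin{proof}
By (\ref{galois}) the algebra $S$ is a direct sum of $\nu$-stable lines indexed by characters. Thus $S\subset\bar K[z_1^{\pm1},\ldots,z_d^{\pm1}]$, the two rings have the same fraction field, and $\nu(z_i)/z_i\in\bar K$. So $\nu$ preserves the $\mathbb Z^d$-grading and commutes with the derivations $E_i=z_i\partial/\partial z_i$.

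Consider the $\C$-algebra generated by the homogeneous components of the $y_i$ and by finitely many generators of the field $\cC$. It is finitely generated, graded and $\nu$-stable. By Seidenberg's theorem the same holds for its normalization, which we take as $\C[X']$.

Near a general point, $X'$ is locally isomorphic to $X$, and the $E_i$ are holomorphic vector fields commuting with $\nu$. A homogeneous component of $y_i$ has the form $P(E_1,\ldots,E_d)y_i$ for a polynomial $P$ over $\C$. Along the local flow it equals $P(E_1,\ldots,E_d)(y_i\circ\Phi_t)$, which is entire in $t$. The elements of $\cC$ are constant along the flow. So general integral curves are entire, and they lift to the normalization. By Lemma \ref{dense}, $\nu$ is complete on $X'$. It is then complete on $Y'$, since $X'\to Y'$ is surjective.

The space $W$ lies in a finite sum of weight spaces of $\C[X']$, and these are finite modules over $\C[Y']$. By the minimality of $K$, the field $\C(X')^\T\subset\bar K$ is algebraic over $\C(Y')$. Since $X'$ is normal, these two fields coincide. Hence the geometric generic fiber has the dense orbit $\Spec\bar K[z_1^{\pm1},\ldots,z_d^{\pm1}]$.

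It remains to see that a non-zero $\nu$-stable ideal of this ring contains $1$. Take a non-zero element with the fewest terms, normalized to have constant term $1$. Its derivative has fewer terms and therefore vanishes. So the element lies in $\bar\cC$ and equals $1$.
\end{proof}

\begin{proof}[Proof of part (2)]
We prove a slightly more general statement by induction on $n$. Let $X$ be any irreducible affine variety with a complete algebraic vector field $\nu$, and let $U\subset X_{\mathrm{reg}}$ be an invariant dense open subset which is not $\A^1$-uniruled. Then there is a tower as in (2) with $U_r$ \'etale over $U$. For $\nu=0$ take $r=0$ and $U_0=U$.

Let $\nu\neq0$. The ideal of $X\setminus U$ is $\nu$-stable, so by (\ref{galois}) the dense $G$-orbit lies in $U$. A unipotent subgroup of $G$ acting non-trivially would make $U$ an $\A^1$-uniruled variety. Hence $G$ acts through a torus, and Lemma \ref{torus} applies.

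Let $U'\subset X'$ be the invariant open set of points over $U$ at which $X'\to X$ is \'etale. Consider the smooth points of $Y'$ with the following property: in the fiber over it, the points with trivial stabilizer form a single orbit, this orbit lies in $U'$, and $X'\to Y'$ is smooth along it. They form a constructible set which is invariant under the flow, and it is dense by Lemma \ref{torus}. Let $U''$ be its interior. Over $U''$ these orbits form a principal $\T$-bundle whose total space is \'etale over $U$.

A $\T$-bundle over $Z\times\C$ becomes trivial after shrinking $Z$. So $U''$ is not $\A^1$-uniruled, and by induction there is a tower for $(Y',U'')$. Pull the $\T$-bundle back to the top of this tower and factor it into $d$ principal $\C^*$-bundles. This gives the tower for $(X,U)$.

Conversely, an invariant lift of a complete vector field to a principal $\C^*$-bundle is complete. So $\nu_r$ is complete, and Lemma \ref{dense} applies to the image of $U_r$.
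\end{proof}

\begin{corollary}\label{density}
Let $X$ be a smooth affine variety of positive dimension with $\bar\kappa(X)\geq0$. Then every complete algebraic vector field preserves every logarithmic pluricanonical form. In particular, $X$ does not have the algebraic density property, that is, the complete fields do not generate the Lie algebra of algebraic vector fields.
\end{corollary}

\begin{proof}
Pull the form back to $U_r$. A logarithmic $m$-canonical form on $U_j$ is the product of $(dz_j/z_j)^{\otimes m}$ with such a form on $U_{j-1}$, and the Lie derivatives along $\nu_j$ and $\nu_{j-1}$ correspond under this identification. Since $\nu_0=0$, they all vanish. The fields preserving a non-zero pluricanonical form are a proper Lie subalgebra.
\end{proof}

\subsection{Dimension at most three}
Now let $n\leq3$ and $\cC=\C$. A general integral curve of $\mu$ is the image of an integral curve of $\nu$, so it extends to a holomorphic map $\C\to Y$. Multivaluedness of a solution persists under small changes of the initial point. Hence $\mu$ is semicomplete in the sense of \cite{GR}.

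Let $Y^\circ\subset Y$ be the set where $\mu$ is regular. Let $U\subset X_{\mathrm{reg}}$ be the set where $\pi$ is a smooth morphism into $Y^\circ$, and put $V=\pi(U)$. Since $\nu$ is complete, the closed set $Y^\circ\setminus V$ is invariant under the local flow of $\mu$.

For a finite-dimensional $\nu$-stable $K$-subspace $M\subset F$ consider the sheaf $\widetilde M=M\cap\pi_*\cO_U$ on $V$. It is coherent, because \'etale locally evaluation along finitely many sections of $U\to V$ embeds it into a free sheaf of finite rank. The field $\nu$ induces on it a connection along $\mu$. For $M=KW$ we have $W\subset H^0(V,\widetilde M)$. So the minimality of $K$ and the coherence of proper direct images give:
\begin{itemize}
\item[$(*)$] No dense open subset of $V$ has a proper morphism onto a variety of smaller dimension.
\end{itemize}

\begin{proof}[Proof of part (3)]
If $\dim Y=0$ we are in case (a). Let $\dim Y=1$. Then $\mu\neq0$ has no poles, since its solutions would branch there. So $Y$ is rational or elliptic. In the second case $V=Y$, contrary to $(*)$. Hence we are in case (b).

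This settles $n\leq2$. Call a differential field \textit{of Riccati type} if it equals $\C(x,w)$ with $\dot x$ and $\dot w$ as in (c). For $n=2$ the field $F$ is of Riccati type. Indeed, in case (a) the Zariski closure of the flow is a commutative linear group with a dense orbit. In case (b) the generic fiber has genus $0$, so it is birational to $\P^1$ over $\C(x)$ by Tsen's theorem. The field $\nu$ has no poles on this $\P^1$, because it preserves a linear system defining a birational map.

It remains to treat $n=3$ and $\dim Y=2$. If $G$ acts through a torus, then apply the previous paragraph to the surface $Y'$ of Lemma \ref{torus}. A rational function $z$ of weight $1$ on $X'$ then gives (c). Otherwise $Z$ is an affine line. Then $K[y_1,\ldots,y_p]=K[z]$ with $\dot z=b_0+b_1z$ and $b_i\in K$, and the line $K$ has no $\nu$-stable complement in $K+Kz$. We have to show that $K$ is of Riccati type.

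By \cite[Theorem B]{GR}, for a suitable model $Y$ the semicomplete field $\mu$ is holomorphic, or it projects to a vector field under a fibration $Y\to B$ whose base and general fiber are rational or elliptic. In the second case the field on $B$ is non-zero and holomorphic, and the poles of $\mu$ lie in fibers, again because solutions do not branch. There are three possibilities.
\begin{itemize}
\item The base and the fibers are rational. Then $K$ is of Riccati type.
\item The fibers are elliptic. By $(*)$ there is a horizontal invariant curve. The flow identifies nearby general fibers. So after a finite base change the fibration is generically a product in which this curve gives the zero section. The vertical part of $\mu$ then vanishes, and we get a non-constant first integral. This is excluded.
\item The base is elliptic and the fibers are rational. Near a polar fiber, three meromorphic solutions give a bimeromorphic trivialization in which $\mu$ is regular. So $\mu$ is holomorphic on another model.
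\end{itemize}

We may therefore assume that $\mu$ is holomorphic. The Zariski closure $H$ of its flow is a commutative algebraic group with a dense orbit, which we identify with $H$. Every integral curve is Zariski dense in $H$. Hence $H\subset V$, and every coherent sheaf on $H$ with a connection along $\mu$ is locally free. If $H$ is linear, then $K$ is of Riccati type.

Assume that $H$ is not linear. By $(*)$ it contains no abelian variety of positive dimension. So it is an extension $\rho:H\to B$ of an elliptic curve by $\C^*$ or by $\C$. In the first case $\rho_*\cO_H=\bigoplus_{i\in\mathbb Z}\mathcal P^i$ for a non-torsion line bundle $\mathcal P$ of degree $0$. In the second case $H$ is the universal vector extension. In both cases $\cO(H)=\C$.

The space $K+Kz$ gives an exact sequence of vector bundles on $H$ with connections $\nabla$ along $\mu$,
\begin{equation}\label{extension}
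0\to\cO\to\cE\to\cN\to0,\qquad\cN\cong\rho^*\cN_0 .
\end{equation}
The bundle attached to the polynomials of degree $\leq m$ in $z$ is $\mathrm{Sym}^m\cE$, since the cokernel of the natural map is a torsion sheaf with a connection. So $W\subset H^0(H,\mathrm{Sym}^m\cE)$ for some $m$. If $\deg\cN_0\leq0$, then $\dim H^0(H,\cN^j)\leq1$ for all $j\geq0$. This would give $\dim_\C W<\infty$, contrary to the minimality of $K$. Thus $\deg\cN_0>0$.

Let $g_{ij}$ be transition functions of $\cN_0$. The cocycle $\mu(g_{ij})/g_{ij}$ is non-zero in $H^1(B,\cO_B)$. On $H$ it is the coboundary of the local coefficients of $\nabla$. This is impossible when $\cO_B$ is a direct summand of $\rho_*\cO_H$. So $H$ is the universal vector extension. Its class spans $H^1(B,\cO_B)$ and $\cO(H)=\C$. Therefore the local coefficients of $\nabla$ have degree exactly $1$ in the fiber coordinate, with a constant leading coefficient.

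Filter $\rho_*\cN^{-1}$ by the degree in the fiber coordinate. All graded pieces are $\cN_0^{-1}$, which has no sections. Hence $H^0(H,\cN^{-1})=0$, and $H^1(H,\cN^{-1})$ has a filtration with all graded pieces equal to $H^1(B,\cN_0^{-1})$. The connection maps each graded piece to the next one by a non-zero scalar. So it is injective on $H^1(H,\cN^{-1})$. It kills the class of (\ref{extension}), and thus the sequence splits. The splitting is compatible with $\nabla$ because $H^0(H,\cN^{-1})=0$. This gives a $\nu$-stable complement of $K$ in $K+Kz$, a contradiction.
\end{proof}

\begin{thebibliography}{99}

\bibitem{An} E. Anders\'en, \textit{Complete vector fields on $(\C^*)^n$}, Proc. Amer. Math. Soc. 128 (2000).

\bibitem{Andre} Y. Andr\'e, \textit{Solution algebras of differential equations and quasi-homogeneous varieties: a new differential Galois correspondence}, Ann. Sci. \'Ec. Norm. Sup\'er. 47 (2014); arXiv:1107.1179.

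\bibitem{ADH} M. Aschenbrenner, L. van den Dries, J. van der Hoeven, \textit{Asymptotic Differential Algebra and Model Theory of Transseries}, Ann. of Math. Stud. 195, Princeton, 2017.

\bibitem{Br} M. Brunella, \textit{Complete polynomial vector fields on the complex plane}, Topology 43 (2004).

\bibitem{EKL} L. Ein, O. K\"uchle, R. Lazarsfeld, \textit{Local positivity of ample line bundles}, J. Differential Geom. 42 (1995).

\bibitem{ES} A. Eremenko, M. Sodin, \textit{The value distribution of meromorphic functions and meromorphic curves from the point of view of potential theory}, St. Petersburg Math. J. 3 (1992).

\bibitem{Fo} F. Forstneri\v c, \textit{Actions of $(\R,+)$ and $(\C,+)$ on complex manifolds}, Math. Z. 223 (1996).

\bibitem{Ga} O. Gabber, \textit{The integrability of the characteristic variety}, Amer. J. Math. 103 (1981).

\bibitem{GS} D. Grigoriev, M. Singer, \textit{Solving ordinary differential equations in terms of series with real exponents}, Trans. Amer. Math. Soc. 327 (1991).

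\bibitem{GR} A. Guillot, J. Rebelo, \textit{Semicomplete meromorphic vector fields on complex surfaces}, J. Reine Angew. Math. 667 (2012).

\bibitem{Ha} T. Hakobyan, \textit{An Ax--Kochen--Ershov theorem for monotone differential-henselian fields}, J. Symb. Log. 83 (2018); arXiv:1608.00046.

\bibitem{Hay} W. K. Hayman, \textit{Meromorphic Functions}, Clarendon Press, 1964.

\bibitem{Ho} L. H\"ormander, \textit{Notions of Convexity}, Birkh\"auser, 1994.

\bibitem{KKL} S. Kaliman, F. Kutzschebauch, M. Leuenberger, \textit{Complete algebraic vector fields on affine surfaces}, Internat. J. Math. 31 (2020); arXiv:1411.5484.

\bibitem{La} R. Lazarsfeld, \textit{Positivity in Algebraic Geometry I}, Springer, 2004.

\bibitem{Le} M. Leuenberger, \textit{Complete algebraic vector fields on Danielewski surfaces}, Ann. Inst. Fourier 66 (2016).

\bibitem{RR} J. Rebelo, H. Reis, \textit{Integrability of vector fields and meromorphic solutions}, arXiv:2205.08626.

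\bibitem{Sc} T. Scanlon, \textit{A model complete theory of valued D-fields}, J. Symb. Log. 65 (2000).

\end{thebibliography}

\end{document}
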